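\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\ep}{\varepsilon}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\title{A spacing problem for chords and hybrid bounds for $\mathrm{GL}_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ be a holomorphic or Maass newform of level $D$, and let $\chi$ be a primitive
character modulo $q$, where $q$ is $1$ or a prime not dividing $D$. By solving a spacing
problem for short chords of a parabola, we prove that
\[
L(1/2+it,g\otimes\chi)\ll_{g,\ep}q^{23/64+\ep}(1+|t|)^{18/55+\ep}.
\]
The exponent $18/55=1/3-1/165$ improves on the sub-Weyl exponent $1/3-1/174$ obtained
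earlier for $q=D=1$. We also prove the hybrid Weyl bound $(q(1+|t|))^{1/3+\ep}$ whenever
$1+|t|\ge q^{1/4}$.
\end{abstract}

\keywords{amplification, spacing problems, subconvexity, hybrid bounds}
\subjclass[2010]{11F66, 11L07, 11L40, 11M41}
\maketitle

\section{Introduction}

Amplification is a basic tool for bounding $L$-functions on the critical line. Following
Duke, Friedlander and Iwaniec \cite{DFI}, one places the $L$-function in a family, weights
the family by a short sum which is large at the chosen member, and estimates the weighted
second moment. For twists of a fixed cusp form by a character modulo $q$, Bykovski\u{\i}
\cite{By} let the form vary at a level divisible by $q$. His approach was developed by
Blomer and Harcos \cite{BH}, by Fouvry, Kowalski and Michel \cite{FKM1}, and by Yang
\cite{Yang}. The moment becomes a sum over integer matrices whose determinant comes from the
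amplifier, and in these works that sum is bounded term by term.

In the theory of exponential sums, the strongest sub-Weyl bounds come from spacing problems.
These go back to Bombieri and Iwaniec \cite{BI} and to Iwaniec and Mozzochi \cite{IM}, and
are now closely tied to decoupling \cite{BD}. In this paper we find cancellation in the sum
over matrices. The spacing problem we meet is a non-commutative relative of the first
spacing problem of \cite{IM}.

Let $F\ge2$. A \emph{chord} is a pair of integers $\cc=(f,f')$ with $F<f<f'\le4F$. Its
length and midpoint are
\[
y=\sqrt{f'/F}-\sqrt{f/F},\qquad s=\tfrac12\big(\sqrt{f'/F}+\sqrt{f/F}\big),
\]
so that $2Fys=f'-f$. For two chords put
\begin{equation}\label{z-def}
\bz_\pm(\cc_1,\cc_2)=\Big(y_1-y_2,\ \ y_1s_1-y_2s_2,\ \
y_1s_1^2-y_2s_2^2-\frac{y_1^3-y_2^3}{12}\pm y_1y_2(s_1-s_2)\Big).
\end{equation}
These are the left and right quotients of two points of the Heisenberg group.

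\begin{proposition}\label{spacing}
For every $\ep>0$ there is $\delta>0$ with the following property. Let
$F^{1/2}\le H\le F^{2/3}$, and let $\mathcal C$ be a set of chords with $f'-f\le H$ and
$Y\le y\le(1+\delta)Y$. For $\Delta>0$, $\mu\ge1$ and either sign, the number of
$(\cc_1,\dots,\cc_4)\in\mathcal C^4$ with
\begin{equation}\label{system}
\bz_\pm(\cc_1,\cc_2)-\bz_\pm(\cc_3,\cc_4)\in
[-\Delta,\Delta]\times\{0\}\times[-\mu Y/F,\mu Y/F]
\end{equation}
is $O_\ep\big(F^{2+\ep}H^2\mu^{1/2}(1+F^{5/2}\Delta)\big)$.
\end{proposition}

From now on $g$ is a holomorphic or Maass cuspidal newform of level $D$ and nebentypus
$\xi_D$, with normalized Hecke eigenvalues $\lambda_g(n)$. We write $T=1+|t|$. The first
application of Proposition \ref{spacing} is to the $t$-aspect. The Weyl bound
$L(1/2+it,g)\ll T^{1/3+\ep}$ is due to Good \cite{Good} for holomorphic forms of level one;
see \cite{BMN}, \cite{AHLQ}, \cite{FS} for general forms. For $D=1$, a preprint of
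Holowinsky, Munshi, Sharma and Streipel \cite{HMSS} gives the exponent $1/3-1/174$. We obtain
a smaller exponent at every level.

\begin{theorem}\label{t-bound}
We have $L(1/2+it,g)\ll_{g,\ep}T^{1/3-1/165+\ep}$.
\end{theorem}

In the proof, an amplifier of length $\sqrt F$ leads to sums of the shape
\[
\sum_{f\asymp F}\nu_f\sum_x\alpha_x\beta_{x+f}\exp\big(2it\arsinh\sqrt{f/x}\big).
\]
A saving of $F^{1/4}$ here recovers the Weyl bound. We save $F^{1/3}$ for arbitrary bounded
coefficients. Cauchy's inequality produces a band matrix built from chords, and Proposition
\ref{spacing} bounds the fourth moment of its singular values.

Next let $q$ be $1$ or a prime not dividing $D$, and let $\chi$ be a primitive character
modulo $q$. Theorem \ref{t-bound} is the case $q=1$ of the following result.

\begin{theorem}\label{ranges}
We have
\[
L(1/2+it,g\otimes\chi)\ll_{g,\ep}(qT)^\ep\times
\begin{cases}
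q^{23/64}T^{1/4}&\text{if } T\le q^{5/16},\\
(qT)^{1/3}&\text{if } q^{1/4}\le T\le q^{1/2},\\
q^{61/184}T^{15/46}&\text{if } q^{1/2}\le T\le q^{43/12},\\
q^{39/110}T^{18/55}&\text{if } T\ge q^{7/2}.
\end{cases}
\]
\end{theorem}

The third bound equals $(qT)^{18/55}$ at $T=q^{43/12}$. Together the four ranges give our
main result.

\begin{theorem}\label{hybrid}
For all real $t$,
\begin{equation}\label{main}
L(1/2+it,g\otimes\chi)\ll_{g,\ep}q^{23/64+\ep}T^{18/55+\ep}.
\end{equation}
If $T\ge q^{1/4}$, then also
\begin{equation}\label{weyl}
L(1/2+it,g\otimes\chi)\ll_{g,\ep}(qT)^{1/3+\ep}.
\end{equation}
\end{theorem}

The Burgess exponent $3/8$ in the $q$-aspect was reached in \cite{By} and \cite{BH}, and
Yang \cite{Yang} proved the bound $(qT)^{3/8+\ep}$. For prime $q$, Fan and Sun \cite{FS}
proved
\[
L(1/2+it,g\otimes\chi)\ll_{g,\ep}q^{3/8+\ep}T^{1/3+\ep},
\]
and \eqref{main} lowers both of their exponents. Bounds of the strength \eqref{weyl} were
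known when $q$ is a high power of a prime \cite{GLQ}, and for twists with trivial central
character \cite{CI}, \cite{PY}. One would most like to have \eqref{weyl} for prime $q$ with
no condition on $T$. We do not prove this: for $T<q^{1/4}$ we obtain only the first bound of
Theorem \ref{ranges}.

\section{The spacing of chords}

This section is devoted to Proposition \ref{spacing}. Suppose that space is tiled by
congruent boxes $B$, and that $B$ contains $n(B)$ members of a finite family. Then the number
of pairs lying a bounded number of boxes apart is $\asymp\sum_Bn(B)^2$. Hence stretching one
side of the boxes by a factor $A\ge1$ multiplies this number by $O(A)$. We may therefore
assume that $F$ is large and that
\[
\Delta=F^{-5/2}.
\]
Fix a Schwartz function $\omega$ on $\mathbb R^2$ with $\widehat\omega\ge0$ compactly
supported and $\widehat\omega(0)>0$. For a finite family $\Xi$ in $\mathbb R^2$ put
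$E_\Xi(u)=\omega(\Delta u)\sum_{\xi\in\Xi}e(u\cdot\xi)$. Then
\begin{equation}\label{mean}
\Delta^2\int_{\mathbb R^2}|E_{\Xi_1}\cdots E_{\Xi_k}|^2\asymp_k
\#\Big\{\xi_i,\xi_i'\in\Xi_i:\ \Big|\sum_{i\le k}(\xi_i-\xi_i')\Big|\le\Delta\Big\}.
\end{equation}
We begin with two lemmas that ignore the third coordinate in \eqref{system}.

\begin{lemma}\label{letters}
For an interval $\tau\subset[F,4F]$, let $\mathcal M(\tau)$ count the integers
$f_1,\dots,f_8\in\tau$ with
\[
\sum(-1)^if_i=0,\qquad \Big|\sum(-1)^i\sqrt{f_i/F}\Big|\le\Delta.
\]
If $\tau$ runs over boundedly overlapping intervals of length $O(H)$, then
$\sum_\tau\mathcal M(\tau)\ll F^{1/2+\ep}H^4$.
\end{lemma}

\begin{proof}
Let $c$ be a small absolute constant. Apply \eqref{mean} and Lemma \ref{decoupling}(1) to the
points $(\sqrt{f/F},f/F)$, cutting each $\tau$ into $O(H/\sqrt F)$ intervals of length at
most $c\sqrt F$. It then suffices to show that there are $O(F^{5/2+\ep})$ solutions in all
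with $|f_i-f_8|\le c\sqrt F$.

Write $f=f_8$, $f_i=f+j_i$ and $A_k=\sum(-1)^ij_i^k$. Then $A_1=0$, and Taylor expansion gives
\begin{equation}\label{taylor}
A_2-\frac{A_3}{2f}+\mathcal R(f)\ll F^{-1/2},\qquad
\mathcal R\ll c^4,\quad \mathcal R'\ll c^4/F.
\end{equation}
If $A_2=0$, then $A_3\ll F$. These conditions are invariant under a common shift of the
$j_i$, and $j_8=0$. So Lemma \ref{eighth} leaves $O(F^{3/2+\ep})$ choices of $(j_i)$, and
there are $O(F)$ choices of $f$.

If $A_2\ne0$, then $|A_3|\asymp F|A_2|$, whence $A_2\ll\sqrt F$. The left side of
\eqref{taylor} has derivative $\asymp|A_2|/F$ on $[F,4F]$, so there are $O(\sqrt F/|A_2|)$
choices of $f$. By shift invariance and Lemma \ref{eighth}, each value of $A_2$ arises from
$O(F^{2+\ep})$ tuples $(j_i)$. Summing over $A_2$ finishes the proof.
\end{proof}

\begin{lemma}\label{sectors}
Let $H/F\le\sigma\le d$. The number of quadruples in $\mathcal C^4$ which satisfy the first
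two conditions in \eqref{system}, together with
$s_1-s_2\ll\sigma$, $s_3-s_4\ll\sigma$ and $s_1-s_3\ll d$, is $O(F^{5/2+\ep}H^2d\sigma)$.
\end{lemma}

\begin{proof}
For an interval $I$, let $E_I$ be formed from the points $(y,ys)$ with $s\in I$. Cover
$[1,2]$ by boundedly overlapping intervals $I$ whose length is a large multiple of $\sigma$.
By \eqref{mean} the count is
\[
\ll\Delta^2\sum_{\operatorname{dist}(I,I')\ll d}\int|E_IE_{I'}|^2
\ll\frac d\sigma\,\Delta^2\sum_I\int|E_I|^4.
\]
Cut each $I$ into $O(\sigma F/H)$ intervals $I_j$ of length $\asymp H/F$, with centres $x_j$.
Since $Y\gg1/F$, the Fourier transform of $E_{I_j}$ is supported where $|\xi_1-Y|\le Y/5$ and
$\xi_2-x_j\xi_1\ll YH/F$. The doubles of these parallelograms have bounded overlap. By Lemma
\ref{decoupling}(2) and Lemma \ref{letters}, the count is
$\ll(d/\sigma)(\sigma F/H)^2F^{1/2+\ep}H^4$.
\end{proof}

The third coordinate enters through a descent on the diameter of a solution. The descent is
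modelled on the high-frequency argument of Guth, Wang and Zhang \cite{GWZ} for the cone.

\begin{proof}[Proof of Proposition \ref{spacing}]
We may assume that $1/F\ll Y\le H/F$ and $\mu\ll F$. Put $\eta=\mu Y/F$, so that
$\Delta\le\eta$. A \emph{solution} is a quadruple satisfying \eqref{system} for one of the
signs. For a solution put
\[
d=\max|s_i-s_j|,\qquad \sigma=\max(|s_1-s_2|,|s_3-s_4|).
\]

We shall use a symmetry. If $\cc_2,\cc_3$ are exchanged and the sign is reversed, the first
two coordinates of the difference in \eqref{system} do not change. The third changes by
$\pm\det(v_1+v_4,v_2+v_3)\ll Y\Delta$, where $v_i=(y_i,y_is_i)$. So the new quadruple is a
solution with $2\eta$ in place of $\eta$.

For $\bz=(z_1,z_2,z_3)$ let $P_\bz(x)=z_1x^2-2z_2x+z_3$. If $\bz=\bz_\pm(\cc_1,\cc_2)$, then
\begin{equation}\label{poly}
\begin{split}
P_\bz(x)&=y_1(s_1-s_2)(s_1+s_2-2x)+z_1(s_2-x)^2+O\big(Y^2(|z_1|+|s_1-s_2|)\big),\\
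P_\bz'(s_2)&=-2y_1(s_1-s_2).
\end{split}
\end{equation}
For a solution, the polynomials of $(\cc_1,\cc_2)$ and $(\cc_3,\cc_4)$ differ by $O(\eta)$ on
$[1,2]$, and their derivatives differ by $O(\Delta)$. Comparing $P_\bz'(s_2)$ with
$P_\bz'(s_4)$, we find
\begin{equation}\label{z1}
z_1(s_2-s_4)\ll Y\sigma+\Delta.
\end{equation}

Let $d_0=\delta^{-1}\max(H/F,\sqrt{\mu/F})$. Call a solution \emph{terminal} if $d\le d_0$,
or if $\sigma\le\mu/(\delta Fd)$ holds before or after the exchange.

\emph{Step 1: there are $O_{\delta,\ep}(F^{2+\ep}H^2\mu^{1/2})$ terminal solutions.}
For $d\le d_0$ this follows from Lemma \ref{sectors}, since
$d_0^2\sqrt F\ll_\delta\mu^{1/2}$. Now let $d>d_0$ lie in a dyadic range, and let
$\sigma\le\mu/(\delta Fd)$. Lemma \ref{sectors} gives the bound
\[
F^{2+\ep}H^2\big(dHF^{-1/2}+\mu F^{-1/2}\big),
\]
which suffices if $d\le\sqrt{\mu F}/H$.

Suppose that $d>\sqrt{\mu F}/H$. Then $\mu\ll F^{1/3}$. We have $|s_2-s_4|\asymp d$, so
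\eqref{z1} and $H^3\le F^2$ show that $y_1-y_2$ and $y_3-y_4$ are $O(1/F)$. Hence there are
$O(FH)$ choices for $\cc_1$, then $O(\mu/d)$ for $\cc_2$, and $O(\mu/d)$ for $f_3-f_4$. The
second coordinate in \eqref{system} now determines $f_3'-f_4'$.

If $f_3'\ne f_4'$, choose $f_3$ in $O(dF)$ ways. Then $\sqrt{f_3'}-\sqrt{f_4'}$ is known up to
$O(F^{-2})$. Its derivative under a common shift of $f_3',f_4'$ is $\gg F^{-3/2}$, so there
are $O(1)$ choices for $f_3'$. The case $f_3\ne f_4$ is symmetric. These cases contribute
\[
\ll F^2H\mu^2/d\ll F^{3/2}H^2\mu^{3/2}\ll F^2H^2.
\]
Finally, if $\cc_3=\cc_4$, then $f_1'-f_1=f_2'-f_2$ and $|y_1-y_2|\le\Delta$. This forces
$\cc_1=\cc_2$, and gives $O(F^2H^2)$ solutions.

\emph{Step 2: descent.} In this step the implied constants do not depend on $\delta$. Take a
solution which is not terminal. Then $Y\le\delta d$, $\eta\le\delta^2Yd^2$ and
$|z_1|\le\delta Y$. By \eqref{poly},
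\[
(s_1-s_2)(s_1+s_2-2x)-(s_3-s_4)(s_3+s_4-2x)\ll\delta d^2
\]
for all $x$ in the convex hull of the $s_i$. Therefore
\[
s_1-s_2-s_3+s_4\ll\delta d,\qquad (s_1-s_2)(s_1-s_3)\ll\delta d^2.
\]
The first relation shows that one factor in the second is $\gg d$. After an exchange if
necessary, we thus have $\sigma\ll\delta d$ and $|s_2-s_4|\asymp d$. As the solution is not
terminal, $\eta\le\delta dY\sigma$. Now \eqref{poly} and \eqref{z1} give
\[
P_\bz(s_2),\ P_\bz(s_4)\ll\delta dY\sigma,\qquad
\max\big(|P_\bz'(s_2)|,|P_\bz'(s_4)|\big)\asymp Y\sigma.
\]
Since $P_\bz$ has degree at most two,
\[
P_\bz'(s_2)+P_\bz'(s_4)=2\,\frac{P_\bz(s_2)-P_\bz(s_4)}{s_2-s_4}\ll\delta Y\sigma.
\]
So both derivatives are $\asymp Y\sigma$ in size. Hence $|P_\bz/P_\bz'|\ll\delta d$ at $s_2$
and $s_4$, and each of these points is within $O(\delta d)$ of a complex root of $P_\bz$.
This remains true if $\bz$ is moved by $(O(\Delta),0,O(\eta))$.

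Let $\mathcal N(\varrho)$ be the number of solutions with $d\le\varrho$. Tile each plane
$z_2=\text{const}$ by $\Delta\times\eta$ boxes $B$. For each sign, and each root $\zeta$ of
the polynomial attached to the centre of $B$, let $n(B,\zeta)$ count the pairs of chords with
$\bz_\pm\in B$ whose midpoints are within $O(\delta\varrho)$ of $\zeta$. (Boxes with a
constant polynomial are omitted.) We have shown that a non-terminal solution with
$d\le\varrho$ consists, up to the exchange, of two such pairs in nearby boxes. The number of
these solutions is therefore $\ll\sum n(B,\zeta)^2$. But any two pairs counted by
$n(B,\zeta)$ form a solution of diameter $O(\delta\varrho)$. Thus, with an absolute constant
$C$,
\[
\mathcal N(\varrho)\le C\mathcal N(C\delta\varrho)+O_{\delta,\ep}(F^{2+\ep}H^2\mu^{1/2}).
\]
Start from $\varrho=1$. After at most $1+\log F/\log(1/C\delta)$ iterations all solutions are
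terminal. The accumulated factor is $O(F^\ep)$ if $\delta$ is small enough.
\end{proof}

\section{Hybrid bounds for $\mathrm{GL}_2$ $L$-functions}

We now prove Theorems \ref{ranges} and \ref{hybrid}. We may assume that $qT$ is large. We
write $A\lesssim B$ for $A\ll_{g,\ep}(qT)^\ep B$, and call a quantity negligible if it is
$O((qT)^{-A})$ for every $A$. After complex conjugation it suffices to treat
$L(1/2-it,g\otimes\chi)$ with $t\ge0$. By the approximate functional equation
\cite[\S5.2]{IK}, this is $\lesssim1+\sup|\mathscr S(N)|$, where
\[
\mathscr S(N)=\sum_n\frac{\lambda_g(n)\chi(n)}{n^{1/2-it}}V\Big(\frac nN\Big),
\qquad 1\ll N\lesssim qT,
\]
and $V$ is supported in $[1,2]$ with $V^{(j)}\ll_j1$. A bounded change of $t$ can be absorbed
in $V$. So we take $t=\max(T,t_0)$ for a large constant $t_0$.

We shall choose parameters $K,E,F$, and put
\[
1\le K\le t^{2/5},\qquad E,F\le qt,\qquad X=t/K^2,\qquad L=\sqrt{EF}.
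\]
Here $F$ exceeds a large constant, and so does $E$ unless $E=1$.

\subsection{Amplification}

We use the level $q$ embedding of \cite{By}, \cite{FKM1} in a geometric form, in the spirit of
\cite{Ven} and \cite{Yang}. Let $G=\mathrm{SL}_2(\mathbb R)$ and $\Gamma=\Gamma_0(Dq)$. A
matrix of positive determinant acts on $G$ after scaling to determinant one. We use the
coordinates
\[
h=n(x)a(y)\bar n(u)=\begin{pmatrix}1&x\\0&1\end{pmatrix}
\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}
\begin{pmatrix}1&0\\u&1\end{pmatrix},\qquad \mathrm dh=\frac{\mathrm dx\dd y\dd u}{y^2}.
\]

We recall the Kirillov model (see \cite{JL}, and \cite{BH2} for a classical account). For
$W\in C_c^\infty(\mathbb R_{>0})$, the representation generated by $g$ contains a smooth cusp
form $\phi_W$ with
\[
\phi_W(n(x)a(y))=\sum_{n\ge1}\frac{\lambda_g(n)}{\sqrt n}W(ny)e(nx),\qquad
\int_{\Gamma_0(D)\backslash G}|\phi_W|^2=c_g\int_0^\infty|W(y)|^2\frac{\mathrm dy}y.
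\]
It has the same Hecke eigenvalues as $g$. Its right derivative along $\bar n(u)$ is
$\phi_{W^*}$, where $2\pi iyW^*=c_g'W-y^2W''$. The constants $c_g,c_g'$ depend only on $g$.

Fix an even smooth $U\ge0$, supported in $[-1/2,1/2]$, with $U(0)>0$. Fix
$w_0\in C_c^\infty(\mathbb R_{>0})$ equal to $1$ on $[1/6,3]$. For real $\tau\lesssim1$ put
$W(y)=y^{i\tau}U(K\log y)$ and $\phi=\phi_W-K^{-2}\phi_{W^*}$. Then
\begin{equation}\label{phi}
\int_0^\infty K^2e^{-K^2u}\phi(h\bar n(u))\dd u=\phi_W(h),\qquad
\int_{\Gamma\backslash G}|\phi|^2\lesssim\frac qK.
\end{equation}
For $x,u>0$ and $s=\log(ty/2\pi x)$, define
\[
\Psi(h)=K^3y^{1-i\tau}x^{-1-it}w_0(2\pi Nx/t)\,U(Ks)\,e^{-K^2u},
\]
and let $\Psi=0$ on the rest of $G$. Put
$\Psi_\chi(h)=\sum_{r\bmod q}\overline\chi(r)\Psi(n(-r/q)h)$. Integrating over $u$ and $s$,
and substituting $x=te^v/2\pi n$, we get
\[
\Big|\int_G\phi\Psi_\chi\Big|=\sqrt q\,\Big|\sum_n
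\frac{\lambda_g(n)\chi(n)}{n^{1/2-it-i\tau}}Z\Big(\frac nN\Big)\Big|,\qquad
Z(\zeta)=\int(U*U)(Kv)e^{it(e^v-v)}w_0\Big(\frac{e^v}\zeta\Big)\dd v.
\]
The function $Z$ is constant on $[1,2]$, and $|Z(1)|\asymp t^{-1/2}$ by stationary phase.
Write $V=VZ/Z(1)$ and apply Mellin inversion to the factor $V$. This gives
\begin{equation}\label{period}
|\mathscr S(N)|^2\lesssim1+\frac tq\sup_{\tau\lesssim1}\Big|\int_G\phi\Psi_\chi\Big|^2.
\end{equation}

The last integral is the inner product on $\Gamma\backslash G$ of $\phi$ with the Poincar\'e
series $\mathsf P(h)=\sum_{\gamma\in\Gamma}\xi_D(a_\gamma)\overline{\Psi_\chi(\gamma h)}$,
where $a_\gamma$ is the upper left entry. For $(\ell,Dq)=1$ let
\[
T_\ell\phi(h)=\ell^{-1/2}\sum_{\gamma\in\Gamma\backslash M_\ell}\xi_D(a_\gamma)\phi(\gamma h),
\]
where $M_\ell$ consists of the integer matrices of determinant $\ell$ whose lower left entry
is divisible by $Dq$. Then $T_\ell^*=\overline{\xi_D}(\ell)T_\ell$, and
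$T_pT_{p'}=T_{pp'}+\xi_D(p)\mathbf 1_{p=p'}$ for primes $p,p'$. Choose $|x_p|=1$ with
$x_p\lambda_g(p)\ge0$, and set
\[
\mathsf A=\Big(\sum_{\sqrt E<p\le2\sqrt E}x_pT_p\Big)
\Big(\sum_{\sqrt F<p\le2\sqrt F}x_pT_p\Big),\qquad p\nmid Dq.
\]
The first factor is omitted if $E=1$. Otherwise we make the two ranges disjoint by changing
$E$ by a bounded factor. Rankin--Selberg theory for $g$ and its symmetric square gives
$\sum_{P<p\le2P}|\lambda_g(p)|^2\asymp P/\log P$ and
$\sum_{p\le2P}|\lambda_g(p)|^4\ll P^{1+\ep}$. By H\"older's inequality, $\phi$ is an
eigenfunction of $\mathsf A$ with eigenvalue $\gtrsim L$. Moreover
\[
\mathsf A\mathsf A^*=\sum_{k,f}\overline{\nu'_k\nu_f}\,T_{kf},\qquad
k\in\{1\}\cup(E,4E],\quad f\in\{1\}\cup(F,4F],\quad (kf,Dq)=1.
\]
Here $\nu'_1\ll\sqrt E$, $\nu_1\ll\sqrt F$, and the other coefficients are $O(1)$. Only $k=1$
occurs if $E=1$.

We apply Cauchy's inequality to $\langle\phi,\mathsf A^*\mathsf P\rangle$ and unfold
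$\langle T_\ell\mathsf P,\mathsf P\rangle$. The set $n(-r_2/q)M_\ell\, n(r_1/q)$ consists of
the matrices $\left(\begin{smallmatrix}a&b/q\\qc&d\end{smallmatrix}\right)$ for which
$\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ is integral,
$\det\gamma=\ell$, $D\mid c$ and $b-ar_1\equiv-r_2(d-cr_1)\bmod q$. So the sum over $r_1,r_2$
produces
\[
\mathfrak C(\gamma)=\sum_{z\bmod q}\chi(z)\overline\chi(az+b)\chi(cz+d).
\]
For the archimedean integral put $z=qx$, and define $\theta$ and $v$ by
\[
\theta=\frac{cz}{cz+d},\qquad e^v=\frac{\ell z}{(az+b)(cz+d)}.
\]
Only the points with $z$, $az+b$, $cz+d>0$ contribute. At such points the matrix above sends
$(z,s,u)$ to $(\gamma z,\ s+v,\ u+2\pi e^s\theta/t)$. Integrating over $u$ and $s$ gives
$K^3t^{-1}J(\gamma)$, where
\begin{equation}\label{J}
J(\gamma)=\int\Big(\frac{\gamma z}z\Big)^{-it}w\Big(\frac{\gamma z}{z_0}\Big)
\overline w\Big(\frac z{z_0}\Big)\Omega(v,\theta)\frac{\mathrm dz}z.
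\end{equation}
Here $w(\zeta)=\zeta^{-i\tau}w_0(\zeta)$, $z_0=qt/2\pi N\gtrsim1$, and
\[
\Omega(v,\theta)=\pi Ke^{(1-i\tau)v}\int e^sU(K(s+v))U(Ks)\,e^{-2\pi e^s|\theta|/X}\dd s.
\]
This function vanishes for $|v|>1/K$, and
$K^{-i}\theta^j\partial_v^i\partial_\theta^j\Omega\lesssim e^{-|\theta|/X}$. From
\eqref{phi} and \eqref{period} we conclude that, for some $\tau$,
\begin{equation}\label{amplified}
|\mathscr S(N)|^2\lesssim1+\frac{K^2}{L^2}\Big|\sum_{k,f}\frac{\nu'_k\nu_f}{\sqrt{kf}}
\sum_{\det\gamma=kf,\ D\mid c}\overline{\xi_D}(a)\mathfrak C(\gamma)J(\gamma)\Big|.
\end{equation}
These sums converge absolutely by \eqref{entries} below. This justifies the unfolding and
shows that $\mathsf P$ is square integrable.

\subsection{The character sums}

Write
\[
m=ad,\qquad n=bc,\qquad \ell=m-n,\qquad \rho=n/\ell.
\]
If $mn\ne0$, then
\begin{equation}\label{theta}
z=\frac dc\cdot\frac\theta{1-\theta},\qquad
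\frac{\gamma z}z=\frac\ell{d^2}\cdot\frac{(\rho+\theta)(1-\theta)}\theta.
\end{equation}
If $q=1$, then $\mathfrak C(\gamma)=1$. Let $q$ be prime. For $q\nmid mn$, the substitution
\eqref{theta} modulo $q$ gives
\begin{equation}\label{generic}
\mathfrak C(\gamma)=\sqrt q\,\overline\chi(bc)\chi^2(d)\mathfrak K(n\overline\ell),\qquad
\mathfrak K(\rho)=\frac1{\sqrt q}\sum_{\theta\bmod q}
\chi(\rho\theta)\overline\chi\big((\rho+\theta)(1-\theta)\big).
\end{equation}
We set $\mathfrak K(0)=\mathfrak K(-1)=0$. In the other cases,
\begin{equation}\label{nongeneric}
\mathfrak C(\gamma)=
\begin{cases}
\overline\chi(a)\chi(d)\big(q\mathbf 1_{q\mid(b,c)}-1\big)&\text{if } q\mid bc,\\
\overline\chi(bc)\sum_z\chi(z(z+d))&\text{if } q\mid a,\\
\chi(bc)\sum_z\chi^2(z)\overline\chi(az+1)&\text{if } q\mid d.
\end{cases}
\end{equation}
The last two sums have size at most $\sqrt q$ unless $q\mid(a,d)$. The next lemma uses the
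Goursat argument described in \cite{FKM2}.

\begin{lemma}\label{weil}
We have $|\mathfrak K|\le2$. Let $j\le8$, let $b,\sigma_i\in\mathbb F_q$ and
$f_i\in\mathbb F_q^\times$, and let each $\mathfrak K_i$ be $\mathfrak K$ or
$\overline{\mathfrak K}$. If one of the sets $\{\sigma_i,\sigma_i+f_i\}$ differs from all the
others, then
\[
\sum_{r\bmod q}e\Big(\frac{br}q\Big)\prod_{i=1}^j
\mathfrak K_i\Big(\frac{r+\sigma_i}{f_i}\Big)\ll\sqrt q.
\]
\end{lemma}

\begin{proof}
For $\rho\ne0,1$, the value $\sqrt q\,\mathfrak K(-\rho)$ is, up to sign, the multiplicative
convolution of $\chi(x)\overline\chi(x-1)$ with itself. So $\mathfrak K(-\rho)$ is, up to a
constant of modulus one, the normalized trace function of the hypergeometric sheaf with
characters $(\chi,\chi;1,1)$. By \cite[Theorem 8.4.2]{Katz}, this sheaf is pure,
geometrically irreducible, tame, and lisse of rank two off $\{0,1,\infty\}$. Its local
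monodromy is a single Jordan block at $0$, a single unipotent block at $\infty$, and a
pseudoreflection at $1$. Hence $|\mathfrak K|\le2$, the geometric monodromy group contains
$\mathrm{SL}_2$, and none of the three local monodromies is scalar.

Suppose that the first set differs from the others. Let $\mathbf G$ be the geometric
monodromy group of the direct sum of the $j$ pulled back sheaves (dualized where necessary)
and the Artin--Schreier sheaf. Let $\mathbf N_i$ be the kernel of the $i$th surjection
$\mathbf G\to\mathrm{PGL}_2$. This projective representation is ramified exactly at
$-\sigma_i$, $-\sigma_i-f_i$ and $\infty$. So the first does not factor through any other. As
$\mathrm{PGL}_2$ is simple, each $\mathbf N_i$ with $i>1$ maps onto the first copy of
$\mathrm{PGL}_2$. Taking commutators, so does $\bigcap_{i>1}\mathbf N_i$. The commutator
subgroup of this intersection acts through $\mathrm{SL}_2$ on the first sheaf and trivially
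on all the others. The tensor product therefore has no coinvariants. Its rank, number of
singularities and Swan conductor are bounded, so Deligne's theorem gives the result.
\end{proof}

\subsection{Analysis of the integral $J(\gamma)$}

On the support of \eqref{J} we have $cz+d\asymp(az+b)/z\asymp\sqrt\ell$. Since
$d/(cz+d)=1-\theta$ and $az/(az+b)=\theta+e^v$, it follows that
\begin{equation}\label{entries}
a,\ d,\ b/z_0,\ cz_0\ll(1+|\theta|)\sqrt\ell.
\end{equation}
The same two identities give
\begin{equation}\label{v}
(\rho+\theta)e^v=\theta(1-\theta),\qquad
z\frac{\mathrm dv}{\mathrm dz}=1-2\theta-e^v=\pm2e^{v/2}\sqrt{\sinh^2(v/2)-\rho}.
\end{equation}
Let $n\ne0$, and take $v$ as the variable. If $\rho>0$, then $J(\gamma)=0$ unless
$\rho\ll K^{-2}$, in which case $J(\gamma)\lesssim1$. For either sign of $\rho$ we obtain
\begin{equation}\label{J-bound}
J(\gamma)\lesssim K^{-1}|\rho|^{-1/2}.
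\end{equation}
Only $|\rho|\lesssim X^2$ makes a non-negligible contribution.

Let $\mathcal G(\ell)$ be the part of the inner sum in \eqref{amplified} with $mn\ne0$. We have
$|\mathfrak C(\gamma)|\le2\sqrt q$, unless $q^2$ divides $m$ or $n$, when
$|\mathfrak C(\gamma)|\le q$. So for $X_1\ge1$,
\begin{equation}\label{trivial}
\text{the terms of $\mathcal G(\ell)$ with $\rho\ll X_1^2$ contribute}\quad
\lesssim\sqrt q\,\ell X_1/K.
\end{equation}

We next bound the terms with $mn=0$. Those with $b=c=0$ contribute $\lesssim q$. If $ad=0$,
then $\rho=-1$ and $\theta\ll1$. By \eqref{entries} and \eqref{J-bound}, such terms contribute
$\lesssim(q+\sqrt{q\ell})/K$. If $c=0\ne b$, then $a\asymp\sqrt\ell$,
$|\mathfrak C(\gamma)|\le(q,b)$, and the phase in \eqref{J} is $-t\log(1+b/az)$ plus a
constant. Integration by parts gives $J(\gamma)\lesssim(1+t|b|/az_0)^{-2}$. So these terms
contribute $\lesssim\sqrt\ell\,z_0/t\ll q\sqrt\ell/N$. In the same way, the terms with
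$b=0\ne c$ contribute $\lesssim\sqrt\ell/(tz_0)\lesssim q\sqrt\ell/N$.

In \eqref{amplified}, all of these give $\lesssim qK^2/L+\sqrt qK+qK^2/N$. If
$N\le qK^2/L$, we use the trivial bound $|\mathscr S(N)|^2\lesssim N$. Otherwise
$qK^2/N\le L\le\sqrt{qE}\,KX$. The terms with $f=1$ are bounded by \eqref{trivial}. We arrive
at
\begin{equation}\label{reduction}
|\mathscr S(N)|^2\lesssim\frac{qK^2}{\sqrt{EF}}+\sqrt{qE}\,KX+\mathscr S^\sharp,\qquad
\mathscr S^\sharp=\frac{K^2}{EF^{3/2}}\sum_k\frac{|\nu'_k|}{\sqrt k}
\Big|\sum_{F<f\le4F}\nu_f\,\mathcal G(kf)\Big|.
\end{equation}

Finally we separate the variables in $\mathcal G$. By Mellin inversion, the product of the two
factors $w$ in \eqref{J} is an integral of $(\gamma z/z)^{i\tau_1}z^{i\tau_2}$ against a
measure of mass $\lesssim1$. Up to a negligible error, $\tau_1,\tau_2\lesssim1$. Put
$t'=t-\tau_1$. Given $e^v>0$, the conditions $z$, $az+b$, $cz+d>0$ say that $c$ has the sign
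of $\theta$ and $d$ has the sign of $1-\theta$. We split into cases according to these signs
and to \eqref{generic}, \eqref{nongeneric}. We then use \eqref{theta} and sum over the
factorizations of $m$ and $n$. The sum over $f$ in \eqref{reduction} becomes $\sqrt q$ times
an integral of forms
\begin{equation}\label{Tk}
\mathcal T_k=\sum_{F<f\le4F}\nu_f\sum_{m-n=kf}\alpha_m\beta_n\,
\mathfrak K(n\overline{kf})\,\mathfrak J\Big(\frac n{kf}\Big).
\end{equation}
Here $\nu_f\ll1$ may have been twisted by a unimodular factor, and $\mathfrak J$ is described
below. The sequences $\alpha,\beta$ vanish at $0$ and do not depend on $k$ or $f$. There are
two kinds of form.
\begin{itemize}
\item \emph{Generic:} $\mathfrak K$ is as in \eqref{generic}, and
$\alpha_m,\beta_n\lesssim1$.
\item \emph{Degenerate:} $\mathfrak K$ is replaced by $1$. One sequence is $\lesssim1$, and
the $j$th term of the other is $\lesssim\mathbf 1_{q\mid j}+\sqrt q\,\mathbf 1_{q^2\mid j}$.
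\end{itemize}
If $q=1$, every form is regarded as degenerate.

\subsection{Estimation of $\mathscr S^\sharp$ for large $t$}\label{large}

Take $E=1$, and choose the parameters in one of two ways:
\begin{align}
t\ge q^{7/2}&:& F&=q^{13/55}t^{12/55},& H&=F^{2/3}q^{-1/6},& K^2&=F^{7/2}/q;\label{A}\\
q^{1/2}\le t\le q^{43/12}&:& F&=\tfrac19(qt^4)^{3/46},& H&=F^{2/3},& K^2&=F^3/\sqrt q.\label{B}
\end{align}
In case \eqref{A} we have $q\le F$ and $X^2=F^{3/2}H$. In case \eqref{B} we have
$q^{3/16}\ll F\le q/9$ and $X^2\asymp\sqrt qF^{5/3}$. In both cases $1\le K\le t^{2/5}$,
$F^{1/2}\le H\le F^{2/3}$, $t'\asymp t$, and
\begin{equation}\label{relations}
qtH\asymp X^3F^2,\qquad q\ll X^2F.
\end{equation}

\begin{lemma}\label{large-t}
In both cases, $\mathscr S^\sharp\lesssim\sqrt q\,KX\sqrt{F/H}$.
\end{lemma}

\begin{proof}
By \eqref{trivial} we may discard $\rho\ll X^2/H$. In the remaining terms $x=-m$ is positive.
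We make a smooth dyadic partition $x/f\asymp X_1^2$, with $X/\sqrt H\le X_1\lesssim X$, and
put
\[
M=X_1^2F,\qquad Z=X/X_1\gtrsim1.
\]
Take $v$ as the variable in \eqref{J}, and write $\varkappa=\cosh(v/2)=1+O(K^{-2})$. By
\eqref{v},
\[
\frac{\gamma z}z=\Big|\frac ad\cdot\frac{1-\theta}{\theta+e^v}\Big|
=\Big|\frac ad\Big|\exp\big(\mp2\arsinh(\varkappa\sqrt{f/x})\big),\qquad
\frac{\mathrm dz}z=\frac{e^{-v/2}\dd v}{2\sqrt{\varkappa^2+x/f}}.
\]
So the measure has mass $\lesssim(KX_1)^{-1}$, and the forms \eqref{Tk} are
$\mathcal T=\sum_{f,x}\alpha_{-x}\beta_{-x-f}\mathcal F(x,x;f)$, where
\[
\mathcal F(x,r;f)=\nu_f\,\mathfrak K(-1-r\overline f)\,A\Big(\frac x{fX_1^2}\Big)
\exp\big(\pm2it'\arsinh(\varkappa\sqrt{f/x})\big)
\]
for $x\in\mathbb R$ and $r\bmod q$. The function $A$ is supported in $[1/2,2]$, and
$A^{(j)}\lesssim1$. It suffices to prove that
\begin{equation}\label{goal}
\mathcal T\lesssim MFH^{-1/2}Z^{5/8}.
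\end{equation}
In case \eqref{B} a degenerate form is trivially $\lesssim MF/q$, so there we may assume that
the form is generic. For every form, $\sum|\alpha_m|^{8/3}$ and $\sum|\beta_n|^2$, taken over
indices $O(M)$, are $\lesssim M$.

\emph{Cauchy's inequality.} Cut $(F,4F]$ into $O(F/H)$ intervals of length at most $H$. Apply
Cauchy's inequality with the interval and $x+f$ outside. The off-diagonal pairs $(f,f')$ are
chords or their reverses. Divide these chords into $O(\log F)$ sets $\mathcal C$ as in
Proposition \ref{spacing}, with $1/F\ll Y\le H/F$. For a chord write $k=f'-f$ and
\[
\mathcal F_\cc(x,r)=\overline{\mathcal F(x,r;f)}\,\mathcal F(x-k,r-k;f').
\]
Let $Q$ be the matrix whose $(x-k,x)$ entry is the sum of $\mathcal F_\cc(x,x)$ over the
$\cc\in\mathcal C$ with $f'-f=k$. It has band width $O(FY)$. Lemma \ref{matrix}, with blocks of
length $\asymp FY$, gives
\[
|\mathcal T|^2\lesssim\frac{FM}H\Big(FM+M^{3/4}\max_{\mathcal C}
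\big(FY\tr(Q^*Q)^2\big)^{1/4}\Big).
\]
Thus \eqref{goal} follows from
\begin{equation}\label{trace}
FY\tr(Q^*Q)^2\lesssim MF^4Z^5.
\end{equation}

\emph{The phase.} We have $\tr(Q^*Q)^2=\sum_j\sum_{x\in\mathbb Z}|R_j(x,x)|^2$, where
\[
R_j(x,r)=\sum_{k_1-k_2=j}\mathcal F_{\cc_1}(x,r)\,\overline{\mathcal F_{\cc_2}(x-j,r-j)}.
\]
Put $\xi=\sqrt{F/x}\asymp1/X_1$. By Taylor expansion, the phase of $\mathcal F_\cc(x-j,\cdot)$
is $\pm2t'\varkappa$ times
\[
y\xi+\Big(\frac{jy}{2F}+\frac{y^2s}2+\frac{ys^2}2-\frac{y^3}{24}\Big)\xi^3
+O\big(Y\xi^3(\xi^2+K^{-2})\big).
\]
The error has the factor $Y$ because the phase vanishes identically when $y=0$. Its bound
persists under repeated application of $\xi\partial_\xi$. Let
$\bz=\bz_-(\cc_1,\cc_2)$, so that $j=2Fz_2$. Then the phase of a term of $R_j$ is
$\pm2t'\varkappa$ times
\begin{equation}\label{phase}
z_1\xi+\tfrac12(z_3+z_1z_2)\xi^3+O\big(Y\xi^3(\xi^2+K^{-2})\big).
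\end{equation}

Put $\Theta=tY/(X_1^3F)$. Differentiating such a term in $x$ gives $\Theta+1/M$ times a term
with the same phase and an amplitude of the same kind. By \eqref{relations},
\begin{equation}\label{Theta}
q\Theta\asymp Z^3FY/H,\qquad q/M\ll Z^2.
\end{equation}
Apply Lemma \ref{gallagher} to each progression $x\equiv r\bmod q$, and open the squares. We
get
\[
\tr(Q^*Q)^2\lesssim MZ^3\sum_{k_1-k_2=k_3-k_4}|\mathfrak S|\,|I|.
\]
The sum is over $\mathcal C^4$. The factor $\mathfrak S\ll1$ is the mean over $r\bmod q$ of a
product of eight values of $\mathfrak K$ or $\overline{\mathfrak K}$. The factor $I$ is an
average over $\xi\asymp1/X_1$, with a smooth amplitude whose logarithmic derivatives are
$\lesssim1$. Its phase is the difference of two phases \eqref{phase}.

Write $\bz_-(\cc_1,\cc_2)-\bz_-(\cc_3,\cc_4)=(\Lambda_1,0,\Lambda_2)$, and note that
$\Lambda_2\ll Y$. Repeated integration by parts shows that $I$ is negligible unless
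\begin{equation}\label{Delta}
\Lambda_1\lesssim\frac{X_1}t+\frac Y{X_1^2}\lesssim\Delta:=\frac1{K^2}+\frac{Z^2H}{FX^2}.
\end{equation}

\emph{Case \eqref{A}.} Here $F^{5/2}\Delta\lesssim Z^2\le H$, and $X_1^2,K^2\ge F^{3/2}$. So
the difference of the phases is $\pm2t'\varkappa$ times
$\Lambda_1\xi+\frac12\Lambda_2\xi^3+O(Y\xi^3/F)$. Suppose that $1+F|\Lambda_2|/Y\asymp\mu$.
The second derivative test, or the trivial bound if $\mu\ll1$, gives
$I\lesssim(1+\Theta^{-1/2})\mu^{-1/2}$. By Proposition \ref{spacing} there are
$\lesssim F^2H^2\mu^{1/2}Z^2$ such quadruples. By \eqref{Theta},
$FY(1+\Theta^{-1/2})\lesssim\sqrt qH$. Summing over dyadic $\mu$, we find
\[
FY\tr(Q^*Q)^2\lesssim MZ^5\sqrt qF^2H^3=MZ^5F^4.
\]

\emph{Case \eqref{B}.} Here $F^{5/2}\Delta\ll\sqrt{q/F}+Z^2$. We apply Lemma \ref{weil} to
$\mathfrak S$, after replacing $r$ by $-r$. The sets $\{\sigma_i,\sigma_i+f_i\}$ are
represented by integers in an interval of length $8F<q$. So $\mathfrak S\ll q^{-1/2}$, unless
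each of the eight endpoints of the chords equals another one. In that event the chords form a
graph with at most four vertices and at most two components. There are $O(F^2H^2)$ such
quadruples. For the others we use $I\lesssim1$, and Proposition \ref{spacing} with
$\mu\asymp F$. This gives
\[
FY\tr(Q^*Q)^2\lesssim HMZ^3F^2H^2\Big(1+\sqrt{F/q}\,(1+F^{5/2}\Delta)\Big)\lesssim MZ^5F^4.
\]
This proves \eqref{trace} in both cases.
\end{proof}

\subsection{Estimation of $\mathscr S^\sharp$ for small $t$}

Now let $t\le\sqrt q$, so that $q$ is a large prime. Take $K=1$ and $X=t$, and use $\theta$ as
the variable in \eqref{J}. Put
\[
R=|\theta(1-\theta)|,\qquad R_1=1+R.
\]
Then $\mathrm dz/z=\mathrm d\theta/R$, and a dyadic range of $R$ has mass $O(R_1^{-1/2})$. By
\eqref{v} we have $|\rho+\theta|\asymp R$. Since $mn\ne0$, we may assume that
$L^{-2}\ll R\lesssim t^2$. In view of \eqref{theta} we can take
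\[
\mathfrak J(\rho)=|\rho+\theta|^{-it'}\,
\Omega\Big(\log\frac{\theta(1-\theta)}{\rho+\theta},\,\theta\Big).
\]
If $R$ exceeds a large constant, we multiply $\mathfrak J$ by $|\rho|^{it'}$ and compensate in
the coefficients. Then $\mathfrak J\lesssim1$, the function $\mathfrak J$ is supported on an
interval of length $O(R)$ inside $\rho\ll R_1$, and
\begin{equation}\label{J-derivative}
\mathfrak J'\lesssim tR^{-1}R_1^{-1/2}.
\end{equation}
A degenerate form is trivially $\lesssim R_1kF^2/q$. So degenerate forms contribute
$\lesssim tL/\sqrt q$ to $\mathscr S^\sharp$, which is admissible in both lemmas below.

For a generic form, write $\mathcal T_k=\sum\alpha_mB_k(m,n)\beta_n$. Group the columns of the
matrix $B_k$ into $O(R_1k)$ progressions of difference $k$ and length $\asymp F$. Each group
meets $O(F)$ rows.

\begin{lemma}\label{small-1}
If $t\le q^{5/16}$, $E\asymp q^{5/16}/t$ and $F=q^{1/4}$, then
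$\mathscr S^\sharp\lesssim q^{23/32}t^{1/2}$.
\end{lemma}

\begin{proof}
As in Burgess's method \cite{Bu}, we use dilations to fill out a complete sum. We claim that,
for $1\le E'\le4E$,
\begin{equation}\label{claim}
\sum_{k\le E',\ q\nmid k}|\mathcal T_k|\lesssim F^{3/2}E'^{\,5/3}(qt)^{1/6}R_1^{3/4}.
\end{equation}
The terms with $(n,k)=d$ give a sum of the same kind with $E'/d$ in place of $E'$, and
$\sum d^{-5/3}$ converges. So we may restrict $B_k$ to the columns with $(n,k)=1$.

Put $\mathcal F(x,r;f)=\nu_f\mathfrak K(r\overline f)\mathfrak J(x/f)$. Summing the squares of
the entries of $B_kB_k^*B_k$, we have
\[
\tr(B_k^*B_k)^3=\sum_j\sum_{(n,k)=1}|R_j(n/k,n\overline k)|^2,
\]
where, with $\sigma=f_1-f_2$,
\[
R_j(x,r)=\sum_{f_1-f_2+f_3=j}\mathcal F(x,r;f_1)\,
\overline{\mathcal F(x+\sigma,r+\sigma;f_2)}\,\mathcal F(x+\sigma,r+\sigma;f_3).
\]
Distinct reduced fractions $n/k$ with the same residue $n\overline k$ are at least $q/E'^{\,2}$
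apart. Apply Lemma \ref{gallagher} to each residue, with $\Theta=t/(FRR_1^{1/2})$, and open the
squares. There are $O(F^5)$ sextuples. By \eqref{J-derivative}, each gives an integral
$\lesssim RF$. By Lemma \ref{weil} the sum over $r$ is $O(\sqrt q)$, except for the $O(F^3)$
sextuples in which every entry is repeated. Since $F^2=\sqrt q$ and $t^2E^2F\ll q$, we obtain
\[
\sum_k\tr(B_k^*B_k)^3\lesssim\Big(\frac{E'^{\,2}}q+\Theta\Big)RF\,(qF^3+\sqrt qF^5)
\lesssim qtR_1^{-1/2}F^3.
\]
By Lemma \ref{matrix} and H\"older's inequality, the left side of \eqref{claim} is
\[
\lesssim F(R_1E'^{\,2})^{5/6}(qtR_1^{-1/2}F^3)^{1/6},
\]
as claimed. Insert \eqref{claim} in \eqref{reduction}, with $E'=1$ and with $E'=4E$. We get
\[
\mathscr S^\sharp\lesssim(qt)^{2/3}E^{1/6}\ll q^{23/32}t^{1/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{small-2}
If $q^{1/4}\le t\le q^{1/2}$, $E=1$ and $F\asymp q^{2/3}t^{-4/3}$, then
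$\mathscr S^\sharp\lesssim(qt)^{2/3}$.
\end{lemma}

\begin{proof}
Expand $\tr(B_1^*B_1)^2$ as a sum over $f_1-f_2+f_3-f_4=0$ and over $n\ll R_1F\lesssim q$. The
$O(F^2)$ quadruples in which every entry is repeated contribute $\lesssim R_1F^3$. For any
other quadruple, the product of the four factors $\mathfrak J$ has total variation
$\lesssim tR_1^{-1/2}$. So completion, Lemma \ref{weil} and partial summation bound the sum
over $n$ by $\lesssim\sqrt q\,tR_1^{-1/2}$. Since $R_1\lesssim t^2$ and $\sqrt q\le t^2$, the
trace is $\lesssim t^3R_1^{-1/2}F^3$. By Lemma \ref{matrix},
\[
R_1^{-1/2}\mathcal T_1\lesssim FR_1^{1/4}(t^3R_1^{-1/2}F^3)^{1/4}\lesssim tF^{7/4}.
\]
Hence $\mathscr S^\sharp\lesssim\sqrt q\,tF^{1/4}\ll(qt)^{2/3}$.
\end{proof}

\subsection{Conclusion}

Insert Lemmas \ref{small-1}, \ref{small-2} and \ref{large-t} in \eqref{reduction}. In each case
the bound for $\mathscr S^\sharp$ has the same order as $qK^2/\sqrt{EF}$, and it dominates
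$\sqrt{qE}\,KX$. In the four ranges of Theorem \ref{ranges}, taken in order, we therefore have
\[
|\mathscr S(N)|^2\lesssim q^{23/32}t^{1/2},\qquad (qt)^{2/3},\qquad
q^{61/92}t^{15/23},\qquad q^{39/55}t^{36/55}.
\]
The last two are $\sqrt qF^{5/2}$ in case \eqref{B} and $F^3$ in case \eqref{A}. This proves
Theorem \ref{ranges}. The four ranges cover all $T\ge1$, and in its own range each bound is at
most $q^{23/64}T^{18/55}$. The last three ranges cover $T\ge q^{1/4}$, and there each bound is
at most $(qT)^{1/3}$. Theorem \ref{hybrid} follows.

\appendix
\section{Mean value estimates}

Part (1) of the first lemma is the decoupling theorem of Bourgain and Demeter
\cite[Theorem 1.1]{BD} at $p=8$, combined with parabolic rescaling and H\"older's inequality.
Part (2) follows by interpolation between $L^2$ and $L^\infty$; see \cite[Lemma 6.1]{TVV}.

\begin{lemma}\label{decoupling}
Let $E_1,\dots,E_J$ be Schwartz functions on $\mathbb R^2$.

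\textup{(1)} Let $I_1,\dots,I_J\subset[1,2]$ be consecutive intervals of length
$\asymp\sigma$. If $\widehat E_j$ is supported within $O(\sigma^2)$ of
$\{(r,r^2):r\in I_j\}$, then
$\|\sum E_j\|_8^8\ll_\ep J^{4+\ep}\sum\|E_j\|_8^8$.

\textup{(2)} If the $\widehat E_j$ are supported in parallelograms whose doubles have bounded
overlap, then $\|\sum E_j\|_4^4\ll J^2\sum\|E_j\|_4^4$.
\end{lemma}

The next estimate is an eighth moment of Bombieri--Iwaniec type \cite{BI}. Its first part is
contained in \cite[Theorem 1]{GM}. For the second part, the count is largest at $n=0$, and
there one covers the range of $A_3$ by $O(N)$ intervals of length $N^2$.

\begin{lemma}\label{eighth}
For integers $j_1,\dots,j_8\in[1,N]$ put $A_k=\sum(-1)^ij_i^k$. There are $O(N^{4+\ep})$ tuples
with $A_1=A_2=0$ and $A_3\ll N^2$. Uniformly in $n$, there are $O(N^{5+\ep})$ tuples with
$A_1=0$ and $A_2=n$.
\end{lemma}

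We also use Gallagher's inequality \cite{Gal} in the following form.

\begin{lemma}\label{gallagher}
If the points $x_i$ are at least $\eta$ apart, $R\in C_c^1(\mathbb R)$ and $\Theta>0$, then
\[
\sum_i|R(x_i)|^2\le(\eta^{-1}+\Theta)\int|R|^2+\Theta^{-1}\int|R'|^2.
\]
\end{lemma}

\begin{lemma}\label{matrix}
Partition the columns of a finite matrix $B$ into groups. Let $\beta^{(i)}$ be the restriction
of $\beta$ to the $i$th group. Let $\alpha^{(i)}$ be the restriction of $\alpha$ to the rows
having a nonzero entry in that group. For $l\ge1$,
\[
\Big|\sum_{m,n}\alpha_mB(m,n)\beta_n\Big|\le\big(\tr(B^*B)^l\big)^{1/2l}
\Big(\sum_i\big(\|\alpha^{(i)}\|_2\|\beta^{(i)}\|_2\big)^{2l/(2l-1)}\Big)^{1-1/2l}.
\]
\end{lemma}

\begin{proof}
Normalize the nonzero $\beta^{(i)}$ to get orthonormal vectors $u_i$. The left side is at most
$\sum_i\|\alpha^{(i)}\|_2\|\beta^{(i)}\|_2\|Bu_i\|_2$. By Jensen's inequality,
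$\sum_i\|Bu_i\|_2^{2l}\le\tr(B^*B)^l$. Now apply H\"older's inequality.
\end{proof}

\begin{thebibliography}{HMSS}

\bibitem[AHLQ]{AHLQ} K. Aggarwal, R. Holowinsky, Y. Lin and Z. Qi, \emph{A Bessel delta method
and exponential sums for $\mathrm{GL}(2)$}, Q. J. Math. \textbf{71} (2020), 1143--1168.

\bibitem[BH1]{BH} V. Blomer and G. Harcos, \emph{Hybrid bounds for twisted $L$-functions},
J. Reine Angew. Math. \textbf{621} (2008), 53--79.

\bibitem[BH2]{BH2} V. Blomer and G. Harcos, \emph{The spectral decomposition of shifted
convolution sums}, Duke Math. J. \textbf{144} (2008), 321--339.

\bibitem[BI]{BI} E. Bombieri and H. Iwaniec, \emph{Some mean-value theorems for exponential
sums}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{13} (1986), 473--486.

\bibitem[BMN]{BMN} A. R. Booker, M. B. Milinovich and N. Ng, \emph{Subconvexity for modular
form $L$-functions in the $t$ aspect}, Adv. Math. \textbf{341} (2019), 299--335.

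\bibitem[BD]{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling
conjecture}, Ann. of Math. (2) \textbf{182} (2015), 351--389.

\bibitem[Bu]{Bu} D. A. Burgess, \emph{On character sums and $L$-series. II}, Proc. London
Math. Soc. (3) \textbf{13} (1963), 524--536.

\bibitem[By]{By} V. A. Bykovski\u{\i}, \emph{A trace formula for the scalar product of Hecke
series and its applications}, J. Math. Sci. \textbf{89} (1998), 915--932.

\bibitem[CI]{CI} J. B. Conrey and H. Iwaniec, \emph{The cubic moment of central values of
automorphic $L$-functions}, Ann. of Math. (2) \textbf{151} (2000), 1175--1216.

\bibitem[DFI]{DFI} W. Duke, J. Friedlander and H. Iwaniec, \emph{Bounds for automorphic
$L$-functions}, Invent. Math. \textbf{112} (1993), 1--8.

\bibitem[FS]{FS} Y. Fan and Q. Sun, \emph{A Bessel $\delta$-method and hybrid bounds for
$\mathrm{GL}_2$}, arXiv preprint, August 2020.

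\bibitem[FKM1]{FKM1} \'E. Fouvry, E. Kowalski and Ph. Michel, \emph{Algebraic twists of modular
forms and Hecke orbits}, Geom. Funct. Anal. \textbf{25} (2015), 580--657.

\bibitem[FKM2]{FKM2} \'E. Fouvry, E. Kowalski and Ph. Michel, \emph{A study in sums of
products}, Philos. Trans. Roy. Soc. A \textbf{373} (2015), 20140309.

\bibitem[Ga]{Gal} P. X. Gallagher, \emph{The large sieve}, Mathematika \textbf{14} (1967),
14--20.

\bibitem[GLQ]{GLQ} Z. Gao, S. Luo and Z. Qi, \emph{Hybrid Weyl-type bound for $p$-power twisted
$\mathrm{GL}(2)$ $L$-functions}, arXiv:2303.03744.

\bibitem[Go]{Good} A. Good, \emph{The square mean of Dirichlet series associated with cusp
forms}, Mathematika \textbf{29} (1982), 278--295.

\bibitem[GM]{GM} L. Guth and D. Maldague, \emph{Small cap decoupling for the moment curve in
$\mathbb R^3$}, Anal. PDE \textbf{17} (2024).

\bibitem[GWZ]{GWZ} L. Guth, H. Wang and R. Zhang, \emph{A sharp square function estimate for
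the cone in $\mathbb R^3$}, Ann. of Math. (2) \textbf{192} (2020), 551--581.

\bibitem[HMSS]{HMSS} R. Holowinsky, R. Munshi, P. Sharma and J. Streipel, \emph{Sub-Weyl bound
for $\mathrm{GL}(2)$ via trivial delta}, arXiv:2503.00656.

\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc.
Colloq. Publ. 53, 2004.

\bibitem[IM]{IM} H. Iwaniec and C. J. Mozzochi, \emph{On the divisor and circle problems},
J. Number Theory \textbf{29} (1988), 60--93.

\bibitem[JL]{JL} H. Jacquet and R. P. Langlands, \emph{Automorphic Forms on $\mathrm{GL}(2)$},
Lecture Notes in Math. 114, Springer, 1970.

\bibitem[Ka]{Katz} N. M. Katz, \emph{Exponential Sums and Differential Equations}, Ann. of
Math. Stud. 124, Princeton Univ. Press, 1990.

\bibitem[PY]{PY} I. Petrow and M. P. Young, \emph{The Weyl bound for Dirichlet $L$-functions of
cube-free conductor}, Ann. of Math. (2) \textbf{192} (2020), 437--486.

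\bibitem[TVV]{TVV} T. Tao, A. Vargas and L. Vega, \emph{A bilinear approach to the restriction
and Kakeya conjectures}, J. Amer. Math. Soc. \textbf{11} (1998), 967--1000.

\bibitem[Ve]{Ven} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and
subconvexity}, Ann. of Math. (2) \textbf{172} (2010), 989--1094.

\bibitem[Ya]{Yang} L. Yang, \emph{Relative trace formula and twisted $L$-functions: the Burgess
bound}, arXiv:2305.10719.

\end{thebibliography}
\end{document}
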